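# Modular forms mod 2 and the vanishing of quadratic twists

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a newform of even weight, trivial character and arbitrary level, with $a_p\equiv 1+p$ mod 4 at some prime above 2. We show that at most $O(X/(\log X)^\delta)$ of its quadratic twists of discriminant up to $X$ and root number $+1$ have vanishing central value. This is the even half of Goldfeld's conjecture for $f$, with a power of the logarithm saved. It applies to $\Delta$ and to every other eigenform of level 1. The proof combines the Hecke action on mod 2 forms of half-integral weight with a study of presentations of pro-2 Galois groups.

## 1. Introduction

The operators $T_p$, $p$ odd, act locally nilpotently on mod 2 modular forms of level 1. Nicolas and Serre [15] determined the algebra they generate, and Monsky [13] found the analog in level 3, where an element of square 0 appears.

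One reason to care about this action is that $\theta=\sum_{n\in\mathbf Z}e(n^2z)$ is $1$ mod 2. Forms of half-integral weight therefore reduce to mod 2 forms of integral weight, and by Waldspurger's theorem the mod 2 Hecke algebras carry information about central values of quadratic twists. Ono and Skinner [16] used this to produce $\gg X/\log X$ nonvanishing twists. We show that, for the following forms, almost all twists of root number $+1$ are nonvanishing.

**Definition 1.1.** Let $f=\sum a_ne(nz)$ be a newform of weight $2k$ on $\Gamma_0(N)$. We say $f$ has *full 2-torsion* if, in some completion of its coefficient field above 2, $a_p\equiv 1+p \pmod 4$ for all $p\nmid 2N$.

The property is preserved by quadratic twisting. Every eigenform of level 1 has it, by Hatada [7]. So does the form attached to an elliptic curve with rational 2-torsion $(\mathbf Z/2)^2$, and so does any newform congruent mod 4 to one of these. The level 3 newform $\eta(z)^6\eta(3z)^6$ used in [13] is another example; see the remark in section 5.

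**Theorem 1.2.** *Suppose $f$ has full 2-torsion. There is a $\delta>0$ such that the number of fundamental discriminants $|D|\le X$ for which $f\otimes\chi_D$ has root number $+1$ and $L(f\otimes\chi_D,k)=0$ is $O_f(X/(\log X)^\delta)$.*

In particular $L(\Delta\otimes\chi_D,6)\neq0$ for almost all $D>0$; Kohnen [10] obtained a positive proportion. For elliptic curves, Goldfeld's conjecture follows from Smith's work on Selmer groups [20], [21] and the 2-converse theorem of OpenAI [17]; see also Burungale and Tian [3]. We prove nothing about $L'(f\otimes\chi_D,k)$, or about forms without full 2-torsion.

Let $V$ be the self-dual 2-adic representation attached to $f$, and let $h(V)$ be the dimension of its global $H^1$. The theorem has two halves.

Sections 3 to 6 show that if the root number is $+1$, then $L(f,k)\ne0$ exactly when $h(V)=1$. The plan is that of [17] for elliptic curves: interpolate Kato's classes over quadratic twists, choose a coefficient of least normalized valuation, and move it around by deletion and contraction in graphs of residue symbols. Measures on such twists also appear in [11]. We carry out the plan in all weights and over all coefficient rings, using a Ramsey argument for the graphs. Section 4 replaces the 2-parity theorem that is available for elliptic curves.

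Sections 7 to 9 show that $h=1$ for almost all twists. The strategy is Smith's: vary several primes at once to randomize each successive pairing, and change the lattice when a pairing degenerates. We implement it with random lifts of Frobenius elements to a free group and an inequality from communication complexity [1]. This handles long chains of isogenies and gives the power of $\log X$.

## 2. Preliminaries on the Galois group

Fix embeddings of $\overline{\mathbf Q}$ in $\mathbf C$ and $\overline{\mathbf Q}_2$, the second giving the completion in Definition 1.1. Let $E/\mathbf Q_2$ be a large enough finite extension, with integers $O$, uniformizer $\varpi$ and residue field $\mathbf F$. We normalize $v(2)=1$, and a bar denotes reduction mod $\varpi$. Let $\Sigma$ be the set of primes dividing $2N$. We write $\chi_n$ for the character of $\mathbf Q(\sqrt n)$.

The representation $\rho$ on $V=E^2$ has cyclotomic determinant, and the arithmetic Frobenius $\varphi_p$ has trace $p^{1-k}a_p$. Let $\langle\,,\rangle:V\times V\to E(1)$ be the determinant pairing. We use the following standard facts.

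- $V$ is absolutely irreducible, and the image of $\rho$ contains a scalar other than 1.
- $H^0(\mathbf Q_p,V)=0$ for every $p$. So $H^1(\mathbf Q_p,V)=0$ for odd $p$, while $H^1(\mathbf Q_2,V)$ is a plane in which the Bloch–Kato line $H^1_f$ is its own orthogonal complement.

**Definition 2.1.** A Galois-stable lattice $T\subset V$ is *even* if the action on $T/2T$ is trivial.

Let $c$ be a complex conjugation. An even lattice is stable under $(1-c)/2$, so it has a basis $e_+,e_-$ with $ce_\pm=\pm e_\pm$. By irreducibility there are only finitely many even lattices up to scaling.

**Lemma 2.2.** *Even lattices exist.*

*Proof.* Write $\rho(g)=\begin{pmatrix}a&b\\ b'&d\end{pmatrix}$ in a basis of eigenvectors of $c$. By Chebotarev, $\operatorname{tr}\equiv1+\det \pmod 4$. Applying this to $g$ and $cg$ gives $a\equiv d\equiv1\pmod 2$. Hence
$$bb'=(a-1)(d-1)+\operatorname{tr}-1-\det\equiv0\pmod 4 .$$
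If $v(b)$ is least at $g$ and $v(b')$ is least at $g'$, then both are least at one of $g$, $g'$, $gg'$. So the two minima add up to at least 2, and we rescale one basis vector. ∎

For a finite set of primes $S\supset\Sigma$, let $G_S$ be the Galois group of the maximal pro-2 extension of $\mathbf Q$ unramified outside $S$ and $\infty$. Then $\rho$ factors through $G_S$. The number $h(V)=\dim H^1(G_S,V)$ does not depend on $S$.

Let $\gamma$ be an element of inertia at 2 with cyclotomic character 5. For odd $p\in S$ let $x_p$ generate an inertia group at $p$. The elements $c,\gamma,x_p$ are dual to the basis $-1,2,p$ of $H^1(G_S,\mathbf Z/2)$. So the free pro-2 group $F_S$ on these letters maps onto $G_S$; call the kernel $\mathcal R$.

Choose $y_p\in F_S$ lifting a Frobenius element in the decomposition group containing $x_p$, and put
$$r_p=y_px_py_p^{-1}x_p^{-p},\qquad r_\infty=c^2 .$$
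The local pro-2 group at 2 has three generators and one relation. Lifting the generators to $F_S$ turns the relation into an element $r_2\in\mathcal R$.

**Lemma 2.3** (see Koch [9]). *The $r_v$ with $v\neq2$ generate $\mathcal R$ as a normal subgroup. In $\mathcal R^{ab}$ we have $r_2=\sum_{v\ne2}\alpha_vr_v$, where each $\alpha_v\in\mathbf Z_2[[G_S]]$ has odd augmentation.*

*Proof.* $H^2(G_S,\mathbf Z/2)$ is dual to $\mathcal R/\mathcal R^2[\mathcal R,F_S]$, and the value of a class on $r_v$ is its invariant at $v$. This cohomology group embeds in the Brauer group of $\mathbf Z[1/S]$. So a class is determined by its invariants, and they sum to 0. Hence the $r_v$ generate the quotient, and their product is trivial there. ∎

Until section 9 we make these choices compatibly for all $S$.

**Definition 2.4.** Let $m$ be positive, squarefree and prime to $2N$. The *class at $m$* of a positive integer prime to $2Nm$ is its image in $(\mathbf Z/8Nm)^\times$ modulo squares. Its *label* is its class at 1. It is *admissible* if its label is trivial.

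The classes at $m$ form the Galois group of the largest multiquadratic field unramified outside $2Nm\infty$. So Galois elements have classes too.

## 3. A measure attached to Kato's classes

Fix an even lattice $T$. Let $\mathbf Q_\infty$ be the $\mathbf Z_2$-extension of $\mathbf Q$, and let $\Lambda=O[[t]]$ be its Iwasawa algebra. Let $\Lambda'$ be the localization of $\Lambda$ at the prime $\varpi\Lambda$.

We consider real abelian 2-extensions $K/\mathbf Q$ with $K\cap\mathbf Q_\infty=\mathbf Q$, whose decomposition group at 2 is killed by 2. Put $A=\operatorname{Gal}(K/\mathbf Q)$ and $\mathbf T=T\otimes\Lambda[A]$. Let $S\supset\Sigma$ contain the primes ramified in $K$. A subscript $\chi$ denotes specialization at a character of $A$, with scalars extended as needed.

**Theorem 3.1** (Kato [8]). *There are $\Omega\in\mathbf C^\times$, a linear form $\lambda$ on $H^1(\mathbf Q_2,V)$ with kernel $H^1_f$, and for each $(K,S)$ a class $z\in H^1(G_S,\mathbf T)\otimes_\Lambda\Lambda'$, with these properties.*

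*(a) $z_\chi$ is a nonzero element of $H^1(G_S,\mathbf T_\chi)[1/2]$, which is free of rank 1. The module $H^2(\mathbf Z[1/S],\mathbf T_\chi)[1/2]$ is torsion, and its characteristic ideal divides the index of $z_\chi$.*

*(b) $z_\chi$ depends only on $\chi$ and $S$. Adding a prime $p$ to $S$ multiplies it by $\det(1-p^{-1}\varphi_p\mid\mathbf T_\chi)$.*

*(c) If $\chi$ is trivial on the decomposition groups at $\Sigma$, then $\lambda(z_\chi(0))=L_S(f,\chi,k)/\Omega$.*

This is Theorems 12.4 and 12.5(1)–(3) of [8] for the twists of $f$, with the Euler factors at $S$ removed. These parts hold at the prime 2. The class $z$ is the integral class of [8, §§8, 13] divided by its two smoothing factors. Those have the shape $d^2-d^u\sigma_d$, with $\sigma_d$ nontrivial on $\mathbf Q_\infty$, and so are units of $\Lambda'[A]$. We have also multiplied by a fixed element of $\Lambda$, nonzero at $t=0$, to absorb the change of lattice and the local term in 12.5(3).

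A cocycle $w:F_S\to\mathbf T$ with $w(c)=0$ is given freely by $w(\gamma)$ and the $w(x_p)$. Let
$$\Theta:\mathbf T^{|S|}\to\mathbf T^{|S|-1}$$
send $w$ to the $w(r_p)$, $p$ odd. Its kernel consists of the cocycles of $G_S$ vanishing at $c$. Let $\Delta_\Theta\in\bigwedge^2\mathbf T^{|S|}$ be the vector of signed maximal minors of $\Theta$. Let $b$ be the coboundary of $e_+$, and represent $2z$ by a cocycle $w$ with $w(c)=0$.

**Theorem 3.2.** *We have $b\wedge w=U\Delta_\Theta$ for some $U\in\Lambda[A]$. Up to a unit, $U_\chi$ depends only on $\chi$.*

*Proof.* The ring $\Lambda'[A]$ is local. Modulo its maximal ideal $G_S$ acts by scalars through $\operatorname{Gal}(\mathbf Q_\infty/\mathbf Q)$, and $w(r_p)=(\varphi_p-1)w(x_p)$ with $\varphi_p\ne1$. So the square block $\Theta'$ formed by the columns $w(x_p)$ is invertible over $\Lambda'[A]$. The kernel of $\Theta$ over this ring is then free of rank 2, and $\Delta_\Theta$ generates its exterior square. The identity follows, with
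$$U=\pm\det\big(b(\gamma),w(\gamma)\big)/\det\Theta'\in\Lambda'[A].$$
Adding to $S$ a prime $p$ unramified in $\chi$ adds the row $(\varphi_p-p)w(x_p)$. This multiplies $\det\Theta'_\chi$ by $\det(\varphi_p-p)$, so (b) gives the second assertion.

Since $\Lambda'\cap\Lambda[1/2]=\Lambda$, it remains to show that each $U_\chi$ lies in the principal ideal domain $\Lambda_\chi[1/2]$. Work over this ring. The kernel of $\Theta_\chi$ modulo $b$ is $H^1$. So $U_\chi$ is the index of $z_\chi$ divided by a generator of the characteristic ideal of $\operatorname{coker}\Theta_\chi$.

For any $a\neq0$, the $a$-torsion of $\operatorname{coker}\Theta_\chi$ is the cokernel of $H^1(\mathbf T_\chi)\to H^1(\mathbf T_\chi/a)$, and so is the $a$-torsion of $H^2$. The two torsion modules thus have the same characteristic ideal, and (a) applies. ∎

Now set $t=0$. Since $V$ has no invariants, some coordinate of $b$ at $\gamma$ or at an $x_p$, $p\in\Sigma$, is nonzero. Let $\beta$ be this coordinate, viewed as a linear form on cocycles. When $K$ or $\chi$ is unramified at $\Sigma$, $\beta(b)$ is a fixed nonzero constant. Contracting Theorem 3.2 with $\beta$ gives
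$$\beta(b)w-\beta(w)b=U(0)\,\iota_\beta\Delta_\Theta(0).\tag{3.1}$$
So a fixed nonzero multiple of $z(0)$ is represented by the integral cocycle on the right.

**Definition 3.3.** For $m$ admissible and squarefree, $u(m)=v(U_{\chi_m}(0))$, an element of $[0,\infty]$.

**Corollary 3.4.**

*(1) There is a constant $C$ with $v(L(f\otimes\chi_m,k)/\Omega)\ge u(m)+2\omega(m)-C$ for all such $m$.*

*(2) Let $P$ be a finite set of primes outside $\Sigma$. There are $u_I\in O$, $I\subset P$, such that $u(m)=v\big(\sum_{I\subset m}2^{|I|}u_I\big)$ whenever $m$ is composed of primes of $P$. Here $m$ is identified with its set of prime factors.*

*(3) For $K=\mathbf Q$ and $S=\Sigma$, the class $z(0)$ is nonzero if and only if $u(1)<\infty$ and $h(V)=1$.*

*Proof.* For (1), let $S$ consist of $\Sigma$ and the primes dividing $m$, and specialize at $\chi_m$. If $p\mid m$ then $x_p$ acts by $-1$, and
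$$w(r_p)=2w(y_p)+(y_p-1)w(x_p).\tag{3.2}$$
As $T$ is even, $2\omega(m)$ rows of $\Theta(0)$ are divisible by 2. Now apply $\lambda$ to (3.1). The Euler factors at $\Sigma$ are nonzero and independent of $m$.

For (2), let $K$ be generated by the $\sqrt p$, $p\in P$, and let $\sigma_p\in A$ be the dual basis. Write $U(0)=\sum u_I\prod_{p\in I}(1-\sigma_p)$.

For (3), note that $z(0)\ne0$ if and only if $b\wedge w\neq0$ at $t=0$. Also $\Delta_\Theta(0)\ne0$ if and only if $\ker\Theta(0)$ has rank 2, that is, $h(V)=1$. ∎

## 4. The role of the root number

The argument of this section is a finite-level form of Rubin's formula [18] relating heights to derivatives.

**Theorem 4.1.** *Suppose the root number of $f$ is $+1$ and the class $z(0)$ of Corollary 3.4(3) is nonzero. Then $L(f,k)\neq0$.*

*Proof.* Suppose $L(f,k)=0$. Let $z$ now denote a cocycle representing $z(0)$. Its class at 2 lies in $H^1_f$.

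*Step 1: a Galois element.* Let $G'$ be the subgroup of $G_{\mathbf Q}$ fixing all 2-power roots of 1 and of the primes in $\Sigma$. We claim that some $\varphi\in G'$ has $\det(\rho(\varphi)-1)\ne0$.

If not, $G'$ acts unipotently, and so trivially, since it is normal. Each element of the Kummer subgroup of $G_{\mathbf Q}/G'$ is conjugate to its fifth power. So an open subgroup of it acts unipotently, and again trivially. Then $\rho$ is potentially a sum of integral powers of the cyclotomic character. This is impossible, as Frobenius eigenvalues have absolute value $\sqrt p$.

Change $z$ by a coboundary so that $z(\varphi)=0$. The class $z\cup z$ in $H^2(\mathbf Z[1/\Sigma],E(1))$ is locally trivial, so $z\cup z=dH$ for a continuous cochain $H$. Scale so that $z$ and $H$ are integral.

Since the image of $\rho$ contains a nontrivial scalar, $z$ is nonzero on $\ker\rho$, and its values there span $V$. Choose $g,g'\in\ker\rho$ with $\langle z(g),z(g')\rangle\ne0$. The commutator $[g,g']$ lies in $G'$. Multiplying $\varphi$ by it preserves $\rho(\varphi)$ and $z(\varphi)$, and changes $H(\varphi)$ by $\pm2\langle z(g),z(g')\rangle$. So we may assume $H(\varphi)\ne0$.

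*Step 2: an auxiliary prime.* Let $n$ be large; "bounded" will mean independently of $n$. Choose a prime $\ell$ whose Frobenius agrees with $\varphi$ on $\rho$, $z$ and $H$ mod $2^n$, with $\ell\equiv1\pmod{2^{n+1}}$ and each prime of $\Sigma$ a $2^n$-th power mod $\ell$.

Let $K$ be the subfield of $\mathbf Q(\mu_\ell)$ of degree $2^n$. It is split at $\Sigma$ and $\infty$. Fix an isomorphism $\psi:A\to\mathbf Z/2^n$.

By (3.1), a bounded multiple of Kato's class for $(K,\Sigma\cup\{\ell\})$ at $t=0$ is represented by a cocycle $w$ with values in $T\otimes O[A]$. The Euler factor at $\ell$ has bounded valuation. So after a further bounded scaling and a change by a coboundary, the augmentation of $w$ is $az$ with $a\in O$ and $v(a)$ bounded.

Map $O[A]$ to $(O/2^n)[\varepsilon]$, $\varepsilon^2=0$, by $\sigma\mapsto1+\psi(\sigma)\varepsilon$. Then $w$ maps to $az+\varepsilon z'$, where $dz'=-a\,\psi\cup z$.

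Scale $\lambda$ to be integral on $H^1(\mathbf Q_2,T)$, and put $\mathcal M=\lambda(w)\in O[A]$. By Theorem 3.1(c), $\chi(\mathcal M)$ is proportional to $L_S(f,\chi,k)$. In particular $\mathcal M$ has augmentation 0. The functional equations, with root number $+1$, give
$$\ell\,\mathcal M=\tau^2\mathcal M^\iota .$$
Here $\iota$ inverts the elements of $A$, and $\tau\in\mathbf Z_2[A]$ interpolates the Gauss sums and has augmentation $-1$. Comparing coefficients of $\varepsilon$ gives $2\lambda(z')=0$ in $O/2^n$.

*Step 3: reciprocity.* The cochain $z'\cup z-a\,\psi\cup H$ is a 2-cocycle with values in $(O/2^n)(1)$, so its local invariants sum to 0.

At $\Sigma$ and $\infty$ we have $\psi=0$, and the invariant is that of $z'\cup z$. It is killed by a bounded power of 2. At 2 this holds because pairing with $z$ is a multiple of $\lambda$; at the other places $z$ is a torsion class.

At $\ell$ the cocycle $z$ vanishes mod $2^n$, $H$ is an unramified homomorphism, and $\psi$ is totally ramified. The invariant is a unit times $aH(\varphi)$.

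Hence $v(H(\varphi))\ge n-O(1)$ for all large $n$, a contradiction. ∎

## 5. The Hecke action mod 2 in half-integral weight

In this section and the next, the root number of $f$ is $+1$.

**Theorem 5.1** (Waldspurger). *There is a cusp form $g=\sum c(n)e(nz)$ of weight $k+\frac12$, with algebraic integer coefficients, level supported on $\Sigma$, and character $\nu$ of 2-power order, with these properties.*

*(a) $T(p^2)g=\nu^*(p)a_pg$ for $p\notin\Sigma$, where $\nu^*=\nu\chi_{-1}^k$.*

*(b) For admissible squarefree $m$, $c(m)^2=C\,\nu(m)m^{k-1/2}L(f\otimes\chi_m,k)$ with $C$ constant, and these $c(m)$ are not all 0.*

Indeed some admissible twist has nonzero central value [6]. Its theta lift is then nonzero [24], and the proportionality is [23, Corollaire 2]; see also [2]. A twist removes the odd-order part of $\nu$.

Put $b(m)=c(m)/2^{\omega(m)}$ for admissible squarefree $m$. By Corollary 3.4(1), $2v(b(m))\ge u(m)-O(1)$. So we may scale $g$ to make the least value of $v(b(m))$ equal to 0.

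**Definition 5.2.** $m$ is *good* if $\bar b(m)\neq0$.

Thus good $m$ exist, and *$u$ is bounded on good $m$.*

We write $F[n]$ for the $n$-th coefficient of a form $F$. Let $m$ be squarefree and prime to $2N$. Let $\alpha$ be a class at $m$ such that $mn$ is admissible for $n\in\alpha$. Put
$$F_\alpha=2^{-\omega(m)}\sum_{n\in\alpha}c(mn)e(nz).$$
By [19] this is a cusp form of weight $k+\frac12$, with character $\nu\cdot\left(\frac{4m}{\cdot}\right)$ and level supported on $2Nm$. If $n=n's^2\in\alpha$ with $n'$ squarefree, the Hecke relations give
$$F_\alpha[n]=2^{\omega(n')}b(mn')\kappa(s),\qquad \kappa(s)=\nu^*(s)\sum_{e\mid s}\mu(e)\Big(\frac{mn'}e\Big)e^{k-1}a_{s/e}.\tag{5.1}$$
The function $\kappa$ is multiplicative. Since $a_p\equiv0\pmod 2$, we have $\kappa(s)\equiv\nu(s)\pmod2$ when $s$ is prime to $n'$.

On forms of integral weight with coefficients in $O$, the Galois representations attached to eigenforms give a continuous family of operators $t(g)$, $g\in G_{\mathbf Q}$. It is unramified outside 2 and the level, and satisfies
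$$t(\varphi_\ell)=T_\ell,\qquad t(1)=2,\qquad t(g)t(g')=t(gg')+\det(g')\,t(gg'^{-1}).$$
For characters of 2-power order, $\det\equiv1\pmod\varpi$.

**Lemma 5.3.** *The value $\bar b(mp)$ is the same for all primes $p\in\alpha$. It is 0 if $\alpha$ is trivial.*

*Proof.* If $\alpha$ is nontrivial put $F=F_\alpha/2$. If $\alpha$ is trivial put
$$F=\tfrac12\big(F_\alpha-b(m)\,\theta_\psi\,\theta^{2k}\big),\qquad\theta_\psi=\sum_{s\ge1}\psi(s)e(s^2z),$$
where $\psi$ is the character of $F_\alpha$, taken to vanish on integers not prime to $2Nm$.

By (5.1) and the congruence $\theta^2\equiv1\pmod 4$, the form $F$ is integral. For distinct primes $\ell,\ell'\nmid2Nm$ we have $F[\ell\ell']\equiv0\pmod 2$, and for $\ell\in\alpha$ we have $F[\ell]\equiv b(m\ell)$. The same congruences hold for $F\theta$, which has integral weight.

Let $\tau(g)$ be the reduction of $(t(g)F\theta)[1]$. By Chebotarev, $(t(g)t(g')F\theta)[1]$ reduces to 0 for all $g$ and $g'$. So $\tau(gg')=\tau(gg'^{-1})$, and $\tau$ is invariant under multiplication by squares. It therefore depends only on the class at $m$. Finally $\tau(1)=0$. ∎

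The next lemma comes from the action of inertia at $p$ on the Hecke algebra in level $\Gamma_0(p)$.

**Lemma 5.4.** *Let $p,q,q',r$ be primes not dividing $2Nm$, with $q,q'\ne p$. Suppose that:*

- *$q$ and $q'$ have the same nontrivial class at $m$, and $\left(\frac qp\right)=-\left(\frac{q'}p\right)$;*
- *$pq$ and $r$ lie in $\alpha$, and $\alpha$ is nontrivial.*

*Then $\bar b(mpq)+\bar b(mpq')=\bar b(mr)$.*

*Proof.* Put $F=F_\alpha/2$. Its level $M$ is prime to $p$, and $p\notin\alpha$.

First, $F[pn]\equiv\nu(p)F[n/p]\pmod 2$ for all $n$. To see this, suppose $pn=n's^2\in\alpha$. If $\omega(n')\ge2$ both sides are even. If $n'$ is prime then $n'\neq p$, so $p\mid s$, and we use $\kappa(p^i)\equiv\nu(p)^i$.

So the cusp form
$$Q=\tfrac12\big(U_pF-\nu(p)V_pF\big)\,\theta(pz)$$
is integral. It has weight $k+1$, level $Mp$, and character unramified at $p$. By (5.1), for primes $\ell\nmid2Nmp$ we have, mod 2,
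$$Q[\ell]\equiv b(mp\ell)\ \text{ if }p\ell\in\alpha,\qquad Q[p\ell]\equiv b(m\ell)\,\frac{\kappa(p)-\nu(p)}2\ \text{ if }\ell\in\alpha .$$
In the second formula $\kappa(p)=\nu^*(p)\big(a_p-\left(\frac{m\ell}p\right)p^{k-1}\big)$. Reversing $\left(\frac\ell p\right)$ therefore changes the last factor by 1 mod $\varpi$.

Let $\varphi$ be a Frobenius at $p$, and let $J$ be an element of inertia at $p$ that moves $\sqrt p$. On cusp forms of this level and character,
$$t(gJ\varphi)-t(g\varphi)=\big(t(gJ)-t(g)\big)U_p .\tag{5.2}$$
On $p$-old forms both sides are 0. For a $p$-new eigenform, $J-1$ factors through an unramified quotient line on which $\varphi$ acts by the eigenvalue of $U_p$ [4], and (5.2) again holds.

Apply (5.2) to $Q$ with $g\in\alpha$, and take first coefficients. The element $J$ changes only the symbol mod $p$. By Lemma 5.3 and Chebotarev, the left side reduces to $\bar b(mpq)+\bar b(mpq')$ and the right side to $\bar b(mr)$. ∎

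**Remark.** By [13, §2], $\eta(z)^6\eta(3z)^6\equiv\Delta(z)+\Delta(3z)$ mod 2, so its $a_p$, $p>3$, are even. The identity for $t(g)t(g')$ then shows that $a_p$ mod 4 depends only on $p$ mod 24. For $p=5,7,11,13,17,19,23$ the values are $6,-40,-564,638,882,-556,-840$. So this form has full 2-torsion.

## 6. Graphs attached to products of primes

**Definition 6.1.** A *system* is a list $n_1,\dots,n_r$ of pairwise coprime positive integers, prime to $2N$, with admissible product. Its *value* is $\bar b(p_1\cdots p_r)$, where the $p_i$ are distinct primes with the same labels and mutual Jacobi symbols as the $n_i$.

Such primes exist by Dirichlet's theorem and reciprocity. To see that the value is well defined, it suffices to compare two disjoint choices $p_i$ and $p_i'$. Choose new primes $p_i''$, with the label of $n_i$, whose symbols modulo $p_j$, $p_j'$ and $p_j''$ all equal $\left(\frac{n_i}{n_j}\right)$ for $j\neq i$. Lemma 5.3 lets us pass from either choice to the $p_i''$ one prime at a time.

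An admissible entry is *joined* to another entry if their symbol is $-1$. It is *trivial* if it is joined to none, and a *leaf* if it is joined to exactly one. To *merge* entries is to replace them by their product.

**Lemma 6.2.**

*(1) A system with a trivial entry has value 0.*

*(2) Suppose that merging two entries gives a nontrivial entry. Then reversing the symbols between them changes the value by the value of the merged system.*

*(3) Attaching a leaf to a nontrivial entry preserves the value.*

*(4) Suppose the admissible entry $z$ is joined to exactly two entries $a$ and $a'$, and $a$ carries a leaf other than $a'$. Then merging $a$, $z$ and $a'$ preserves the value.*

*Proof.* (1) is Lemma 5.3. In (2), at least one of the two entries has nontrivial class relative to the remaining entries; take it as $q$ in Lemma 5.4. For (3), detach the leaf using (2), and apply (1).

For (4), let $\Gamma$ be the system without $z$. If $a'$ is trivial in $\Gamma$, remove $a'$ and then $z$ by (3). Otherwise apply (2) to $z$ and $a$, and then (3). The value becomes that of $\Gamma$ plus that of $\Gamma$ with the symbols between $a$ and $a'$ reversed. Now apply (2) again. The leaf at $a$ keeps all merged entries nontrivial. ∎

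From now on a *graph* is a finite simple graph whose vertices are totally ordered and carry labels. Primes $p_i$ *realize* it if they have these labels and, for $i<j$, $\left(\frac{p_i}{p_j}\right)=-1$ exactly when $ij$ is an edge. Every graph can be realized. A graph is *good* if the product of its primes is good.

**Definition 6.3.** A graph is *$j$-null* if, for every nonempty graph with fewer than $j$ vertices, the number of induced copies of it is divisible by $2^j$. Copies must respect order and labels.

**Theorem 6.4.** *If there is a nonempty good graph, then for every $j\geq1$ there is a good $j$-null graph.*

*Proof.* Put $e=4^j$. If $e\mid M$ and $0<i<j$, then $2^j$ divides $\binom Mi$.

Let $\Gamma$ be nonempty and good. It has no trivial vertex. By attaching leaves we arrange that its number $r$ of vertices is divisible by $e$.

Place $e$ disjoint copies of $\Gamma$ one after another. The result is $j$-null, since each count is an integral combination of the $\binom ei$, $0<i<j$. Put $M=(e-1)r$. In the last copy, insert $M$ consecutive isolated vertices with trivial label before each vertex except the first. Each insertion changes the counts by integral combinations of the $\binom Mi$, $0<i<j$. So the resulting graph $\Gamma_0$ is $j$-null. It consists of $r$ intervals of $M+1$ vertices, the $i$-th interval ending with the $i$-th vertex of the last copy.

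Now build a graph in layers $0,\dots,2j+1$, ordered by layer, with all new labels trivial.

- Layer 0 is $\Gamma_0$.
- Each of the layers $1,\dots,2j-1$ is a copy of the vertex set of $\Gamma_0$, each vertex being joined to its counterpart in the previous layer.
- Layer $2j$ has $r$ vertices, called hubs. The $i$-th hub is joined to the whole $i$-th interval of layer $2j-1$.
- Layer $2j+1$ consists of one leaf for each hub.

Each hub is connected to each vertex of its interval in $\Gamma_0$ by a path of even length. By repeated use of Lemma 6.2(4), we may merge the hub with these paths and this interval. Each of the first $e-1$ copies of $\Gamma$ has admissible product, so the merged system is $\Gamma$ with a leaf at each vertex. Our graph is therefore good.

To see that it is $j$-null, count the copies of a pattern with the layer of each vertex prescribed. Some layer among $1,\dots,2j-1$ is unused. The count is then either 0 or the product of a count below that layer and a count above it.

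If the lower part is nonempty, sort its copies by their projection to $\Gamma_0$. This writes the lower count as an integral combination of counts in $\Gamma_0$. If the upper part is nonempty, sort its copies by the set of hubs they belong to. This writes the upper count as an integral combination of the $\binom ri$, $0<i<j$. In either case $2^j$ divides the product. ∎

**Theorem 6.5.** *Suppose $f$ has full 2-torsion and root number $+1$. Then $L(f,k)\neq0$ if and only if $h(V)=1$.*

*Proof.* If $L(f,k)\ne0$ then $z(0)\ne0$, and Corollary 3.4(3) gives $h(V)=1$. For the converse, by that corollary and Theorem 4.1, it is enough to show that $u(1)<\infty$. This is clear if 1 is good, so assume there is a nonempty good graph.

Choose an integer $j$ larger than $u(m)$ for all good $m$, and let $\Gamma$ be good and $j$-null. We use the theorem of Nešetřil and Rödl [14] for ordered labelled graphs. It gives a graph $\Gamma'$ such that, for every coloring by $O/2^j$ of its subsets of size less than $j$, there is an induced copy of $\Gamma$ on which the color of a subset depends only on its isomorphism type.

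Realize $\Gamma'$ by a set $P$ of primes, and color $I$ by the $u_I$ of Corollary 3.4(2). We get a good $m$ with
$$\sum_{I\subset m}2^{|I|}u_I\equiv u_\emptyset\pmod{2^j}.$$
Since $u(m)<j$, it follows that $u(1)=u(m)<\infty$. ∎

## 7. A matrix attached to a twist

The root number now plays no part. Let $n$ be positive, squarefree and prime to $2N$. Let $S$ consist of $\Sigma$ and the primes dividing $n$, and put $h=h(V\otimes\chi_n)$. Let $T$ be an even lattice, with $F_S$ acting through $\rho\otimes\chi_n$.

Let $Z$ be the module of cocycles $w:F_S\to T$ with $w(c)\in Oe_-$. It has rank $2|S|+1$. We write $w_p=w(x_p)$.

For $v\in\Sigma$, $w(r_v)$ is a linear function of the values of $w$ on the lifted local generators. This function depends only on the label of $n$. Let $T_v\subset 2T$ be its image when those values range freely over $T$. By the local dimensions given in section 2, $T_v$ has rank 2.

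**Definition 7.1.** The map $\Phi:Z\to\bigoplus_{p\mid n}T\oplus\bigoplus_{v\in\Sigma}T_v$ has components $\frac12w(r_p)$ and $w(r_v)$. Its *left kernel* consists of the linear forms $\ell$ with $\ell\Phi=0$. We write $\ell_p\in T^*$ for the component of $\ell$ at $p\mid n$.

By (3.2), $\Phi$ is integral. Its kernel is the module of cocycles of $G_S$, and has rank $h+2$. So its left kernel has rank $h+1$.

We next reduce mod $\varpi$. Write $[q/p]\in\mathbf Z/2$ for the additive Legendre symbol. The reduction of $(\rho(g)-1)/2$ is additive in $g$, so its value $M_p$ at $\varphi_p$ depends only on the label of $p$. The exponent of $x_q$ in $y_p$ is $[q/p]$ mod 2, and the contributions of $x_p$ itself cancel. So the row at $p$ of $\bar\Phi w=0$ reads
$$M_pw_p+\sum_{q\mid n,\ q\ne p}[q/p]\,(w_p+w_q)=d_p.\tag{7.1}$$
Here $d_p$ depends only on the label of $p$. As the label varies, $d_p$ runs through all sums of values of $w$ at $c$, $\gamma$ and the $x_v$, $v\in\Sigma$ odd.

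By quadratic reciprocity, the column at $p$ of $\ell\bar\Phi=0$ reads
$$\ell_p\big(M_p+[-1/p]\big)+\sum_{q\mid n,\ q\ne p}[q/p]\,(\ell_p+\ell_q)=d_p',\tag{7.2}$$
where again $d'_p$ depends only on the label of $p$.

**Definition 7.2.** Put $W=\bar T\oplus\bar T^*$.

1. A *solution* is a map $p\mapsto\xi_p=(w_p,\ell_p)\in W$, on the primes dividing $n$, that satisfies (7.1) and (7.2) for some functions $d,d'$ of the label. Its *span* is the affine $\mathbf Z/2$-span of its values.
2. A solution is *skew* if its span contains 0 and elements $(w^1,\ell^1)$, $(w^2,\ell^2)$ with $\ell^1(w^2)\notin\{0,\ell^2(w^1)\}$.
3. $n$ is *regular* if, for every even lattice, every solution takes every value in its span on primes of every label.

**Theorem 7.3.** *Suppose $n$ is regular and $h\ge2$. Then for some even lattice there are $w$ in the kernel and $\ell$ in the left kernel of $\Phi$ whose reductions form a skew solution.*

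*Proof.* We begin with three observations.

(i) The maps $w\mapsto(w_p)_{p\mid n}$ and $\ell\mapsto(\ell_p)_{p\mid n}$ are injective on the two kernels of $\bar\Phi$. For the first, use (7.1) and the fact that all labels occur. The same fact shows that the positive $S$-units map onto $\prod_{v\in\Sigma}\mathbf Q_v^\times$ modulo squares. So the rows of $\bar\Phi$ at $\Sigma$ are jointly surjective, which gives the second.

(ii) Every constant function $p\mapsto\xi$ comes from the two kernels of $\Phi$ by reduction. For $w$, take coboundaries of elements of $\frac12T$. For $\ell$, apply a linear form to the identity
$$\tfrac12w(r_2)=\sum_{v\ \mathrm{odd}}\alpha_v\cdot\tfrac12w(r_v)$$
of Lemma 2.3, noting that each $\alpha_v$ acts as 1 on $\bar T$.

(iii) The direction space of the span of a solution is stable under each operator
$$N_p:(w,\ell)\mapsto\big(M_pw,\ \ell(M_p+[-1/p])\big).$$
To see this, subtract the equations at two primes with the same label and use regularity.

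Write $w^\pm$ for the coordinates of $w\in\bar T$, and put $\ell^\pm=\ell(e_\pm)$. For the label $-1$, $M_p$ is the projection onto $\mathbf Fe_-$. So $N_p$ is the projection that keeps $w^-$ and $\ell^+$.

*The lattice.* We claim that for some $T$ and some $w\in\ker\Phi$, both $p\mapsto\bar w_p^+$ and $p\mapsto\bar w_p^-$ are nonconstant. Start with any $T$. By (i) there is a $w$ for which one of them is nonconstant, say $\bar w^+$.

If $\bar w^-$ is constant, make it 0 by (ii). By (iii), the line $\mathbf Fe_+$ is then stable under all $M_p$. So $T'=Oe_+\oplus\varpi Oe_-$ is even. By (7.1), $w$ takes its values in $T'$, and $\bar w^+$ is unchanged there. Replace $T$ by $T'$ and repeat. The process stops, because there are finitely many even lattices up to scaling. This proves the claim.

*The pair.* By (i), choose $\ell$ in the left kernel with $(\bar\ell_p)$ nonconstant. By (ii), normalize $\bar\ell$, and the reduction $\bar w'$ of each $w'\in\ker\Phi$, to vanish at one fixed prime. The normalized $\bar w'$ form a space of dimension $h$.

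The span of $(\bar w',\bar\ell)$ is now a group. By (iii) it contains $(w'^+_p,0,0,\ell_p^-)$ and $(0,w_q'^-,\ell_q^+,0)$ for all $p$ and $q$, in the coordinates $(w^+,w^-,\ell^+,\ell^-)$. So if no such pair is skew, then
$$\ell_p^-\,w_q'^-=w_p'^+\,\ell_q^+\qquad\text{for all }p,\ q\text{ and }w'.$$
Taking $w'=w$ shows that $\ell^+$ and $\ell^-$ are both nonzero functions. Then every $(w'^+,w'^-)$ is a multiple of $(\ell^-,\ell^+)$. This contradicts $h\ge2$. ∎

## 8. Boxes of twists

Put $R=\log\log X$ and $y=\exp((\log X)^\eta)$, where $\eta\le1/100$ will be fixed in Lemma 8.2. The letter $\delta$ denotes a positive constant that may decrease as we go. Let $s$ be the number of labels.

Cut $(y,\infty)$ into intervals whose endpoints have ratio $1+1/\log X$. A *cell* is the set of primes with a given label in one such interval below $X$. A cell is *low* if it lies below $\exp((\log X)^{1/10})$, and *high* if it lies above $\exp((\log X)^{1/2})$.

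A *box* is the set of all $n=n_0p_1\cdots p_r$, where $n_0$ is fixed and has no prime factor above $y$, and the $p_i$ range over given cells in distinct intervals. We give a box the uniform measure.

**Lemma 8.1.** *All but $O(X/(\log X)^\delta)$ of the $n\le X$ lie in a box contained in $[1,X]$ with these properties.*

*(1) $\omega(n_0)\le2\eta R$ and $r\le2R$. For each label there are at least $R/(20s)$ low cells and at least $R/(20s)$ high cells.*

*(2) The symbols $[q/p]$, for primes $q<p$ dividing $n$ with $p>y$, are jointly within $O(1/\log X)$ of uniform in total variation.*

*Proof.* The $n$ with two prime factors in one interval, or whose box has $r\le 2R$ and extends beyond $X$, number $O(XR/\log X)$. Statement (1) follows from the usual large deviation bounds for the number of prime factors in a given set.

For (2) we use the following bound [5, Lemma 15]. For coefficients of size at most 1, supported on odd squarefree integers,
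$$\sum_{a\le A}\sum_{b\le B}\alpha_a\beta_b\Big(\frac ab\Big)\ll AB\,(A^{-1/3}+B^{-1/3}).\tag{8.1}$$

Call a squarefree $d>1$, prime to $2N$, *bad* if the mean of $\left(\frac pd\right)$ over some cell exceeds $(\log X)^{-3}$ in absolute value. By Siegel–Walfisz no $d\le(\log X)^{30}$ is bad, for large $X$. There are $O(\log^2X)$ cells, and a cell near $x$ has $\gg x/\log^2X$ elements. So by (8.1) the number of bad $d$ in $[A,2A]$ is
$$O\big(A(\log X)^7\min(A,y)^{-1/3}\big).$$
Hence the sum of $1/d$ over bad $d\le X$ is $O((\log X)^{-2})$. We discard the boxes for which $n_0$ has a bad divisor.

Now consider the mean of a nontrivial product of the symbols in (2). If it involves a symbol between two cells, fix all other primes and apply (8.1); the mean is $O(y^{-1/4})$. There are only $\exp(O(R^2))$ such products.

Every other product has the form $\pm\prod\left(\frac{p_i}{d_i}\right)$ with $d_i\mid n_0$. The absolute values of these means sum to at most
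$$\big(1+2^{\omega(n_0)}(\log X)^{-3}\big)^r-1=O(1/\log X).\qquad∎$$

Fix such a box, and put $c_0=1/(40s|W|)$. Call a solution *spread* if, for each label, it takes each value in its span on at least $c_0R$ low cells and at least $c_0R$ high cells of that label. If all solutions for all even lattices are spread, then $n$ is regular.

**Lemma 8.2.** *If $\eta$ is small enough, the following hold for each even lattice.*

*(1) The probability that some solution is not spread is $O((\log X)^{-\delta})$.*

*(2) The probability that $\dim\ker\bar\Phi>B$ is $O(2^{-B}+1/\log X)$.*

*Proof.* By Lemma 8.1 we may treat the symbols as uniform. There are boundedly many choices for the functions $d,d'$ and for an affine subspace $\mathcal A\subset W$. Fix them, let $a=\dim\mathcal A$, and consider the at most $|\mathcal A|^{\omega(n)}$ maps $\xi$ with span $\mathcal A$.

Given $\xi$, choose $a+1$ reference positions $q$ at which its values are affinely independent. For any other position $p$, the symbols between $p$ and the reference positions contribute $\sum[q/p](\xi_p+\xi_q)$ to the equation at $p$. They occur in no other equation outside the reference positions. If these symbols are uniform, the sum is uniform on the direction space of $\mathcal A$.

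So $\xi$ is a solution with probability at most $|\mathcal A|^{-(r-a-1)}$. If $\xi$ is spread, we can take the reference positions to be cells. Then the primes of $n_0$ count as well, and the probability is at most $|\mathcal A|^{-(\omega(n)-a-1)}$.

The expected number of spread solutions is therefore $O(1)$. By Chernoff's bound, the proportion of maps into $\mathcal A$ that are not spread is $O(e^{-c_0R/4})$. So the expected number of solutions that are not spread is $O(|W|^{2\eta R}e^{-c_0R/4})$. We choose $\eta$ with $|W|^{2\eta}<e^{c_0/8}$. Markov's inequality gives both statements, since boundedly many elements of $\ker\bar\Phi$ give the same solution $(w_p,0)$. ∎

## 9. The action of Frobenius on the higher kernels

Keep the box, and fix an even lattice. Let $F$ be the free group $F_S$, where $S$ now contains $\Sigma$ and all primes that occur in the box.

We make the presentation random. For each prime $q$ in a high cell, conjugate its inertia generator and its Frobenius by a Haar-random element of $G_S$. Then choose $y_q\in F$ Haar-randomly among the lifts of that Frobenius. All these choices are independent. The decomposition groups at the other primes are fixed, and their lifts are arbitrary.

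For each $n$ in the box, killing the unused $x_q$ gives a presentation as in section 2, and so a matrix $\Phi$. The number $h$ does not depend on the choices. Probabilities below refer both to $n$ and to the choices.

Fix $0<\epsilon<\min(c_0/2,\eta/4)$ and put $J=\lfloor\epsilon R\rfloor$. Let $3\le m\le J+2$. Choose one high cell and $m-1$ low cells of the box, with variable primes $q_1$ and $q_2,\dots,q_m$, and fix the other primes. A *cylinder intersection* is an intersection of $m$ sets of tuples $(q_1,\dots,q_m)$, membership in the $a$-th set being independent of $q_a$.

**Definition 9.1.** Let $a\neq b$. Let $F$ act on $(\mathbf Z/2)[X_i:i\neq a,b]/(X_i^2)$, with $x_{q_i}$ acting by $1+X_i$ and all other generators acting trivially. Take the cocycle that is 1 on $x_{q_b}$ and 0 on the other generators. Then $\mu_{ab}\in\mathbf Z/2$ is the coefficient of $\prod X_i$ in its value at $y_{q_a}$.

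Let $\Psi$ be the matrix whose row at $q_a$ is $\sum_{b\ne a}\mu_{ab}w_{q_b}$, and whose other rows are 0.

**Lemma 9.2.** *The tuples $(q_1,\dots,q_m)$ can be partitioned into $\exp(O(R^4))$ cylinder intersections, on each of which $\Phi-2^{m-2}\Psi$ is constant mod $2^{m-1}$.*

*Proof.* View a cocycle as an affine action on $T$. For $\varepsilon_b\in\{0,1\}$, let $x_{q_b}$ act by $v\mapsto(1+X_b)v+\varepsilon_bw_{q_b}$, where $X_b=-2\varepsilon_b$. For $g\in F$ the cocycle rule gives
$$w(g)=A+\sum_b\varepsilon_bB_bw_{q_b}.$$
Here $A$ and the $B_b$ are multilinear polynomials in the $X_i$, with coefficients in $T$ and $\operatorname{End}T$ respectively.

Expand in the monomials $\prod_{i\in I}\varepsilon_i$. By Möbius inversion, the coefficient for $I$ depends only on $g$ and on the $q_i$, $i\in I$. For nonempty $I$ it is congruent mod $2^{|I|}$ to
$$2^{|I|-1}\sum_{b\in I}\Big(\text{coefficient of }\prod_{i\in I,\ i\ne b}X_i\text{ in }B_b\Big)w_{q_b}.$$
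Since $T$ is even, $B_b$ mod 2 is computed as in Definition 9.1.

Apply this to the elements $g$ that define the rows of $\Phi$, and set all $\varepsilon_i=1$. The terms with $|I|=m$ vanish mod $2^{m-1}$. In the row at $q_a$, the term in which $I$ omits only $a$ gives $2^{m-2}\Psi$. Every other term is independent of at least one variable.

The rest of (3.2) is determined by $\rho(y_p)$ and by the parities of the exponents of the generators in $y_p$. Each of these depends on at most two of the variables. Prescribing all the data takes $O(R^4)$ bits, and each prescription defines a cylinder intersection. ∎

Put
$$\mathcal N=\mathop{\mathbf E}_{q_2^0,q_2^1,\dots,q_m^0,q_m^1}\ \Big|\mathop{\mathbf E}_{q_1}\prod_{\iota\in\{0,1\}^{m-1}}(-1)^{\mu_{12}(q_1,q_2^{\iota_2},\dots,q_m^{\iota_m})}\Big| .$$
By $m-1$ applications of Cauchy–Schwarz [1], every cylinder intersection $C$ satisfies
$$\big|\mathbf E\,1_C(-1)^{\mu_{12}}\big|\le\mathcal N^{1/2^{m-1}}.\tag{9.1}$$

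**Lemma 9.3.** *The expectation of $\mathcal N$ over the random presentation is $O(y^{-1/4})$.*

*Proof.* By Page's theorem, with a suitable $c_1>0$, at most one real primitive character of conductor up to $\exp((\log X)^{1/5})$ has a real zero above $1-c_1(\log X)^{-1/5}$. For large $X$ its conductor has a prime factor outside $\Sigma$. At a cost of $O(y^{-1/4})$, we may assume that the $q_i^0,q_i^1$ are distinct from this prime and from each other. Fix them.

Let $F'\to G'$ be the presentation for $\Sigma$ together with these primes. The image of $y_{q_1}$ in $F'$ is a random lift of a random conjugate of Frobenius. So its law is invariant under conjugation, and these images are independent for different $q_1$.

Let $\mathcal B=(\mathbf Z/2)[X_3,\dots,X_m]/(X_i^2)$, the group ring of $\Gamma=(\mathbf Z/2)^{m-2}$. Map $F'$ onto $\mathcal B\rtimes\Gamma$ as follows. Both $x_{q_2^0}$ and $x_{q_2^1}$ go to $1\in\mathcal B$. For $i\ge3$, both $x_{q_i^0}$ and $x_{q_i^1}$ go to $1+X_i\in\Gamma$. The other generators go to the identity.

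The product in $\mathcal N$ is then $\Xi(y_{q_1})$, where $\Xi(a,g)$ is $-1$ raised to the coefficient of $X_3\cdots X_m$ in $a$. By independence, replacing each $\Xi(y_{q_1})$ by its expectation costs $O(y^{-1/4})$.

The group $\Gamma$ is the Galois group of $K_0=\mathbf Q\big(\sqrt{q_i^0q_i^1}:i\ge3\big)$. Suppose $q_1$ has Frobenius $g\neq1$ in $\Gamma$. Conjugation by $a'\in\mathcal B$ adds $(g-1)a'$ to $a$, and for some $a'$ this changes the sign of $\Xi$. So the expectation is 0.

On the kernel of $F'\to\Gamma$, the function $\Xi$ is a character. If it is nontrivial on the relation subgroup, all expectations are 0. Otherwise it is a quadratic character of $G_{K_0}$, ramified above $q_2^0$, and the expectation for a split $q_1$ is its average over the primes above $q_1$. Its twists by the characters of the label remain nontrivial.

It remains to bound sums of these characters over the primes of $K_0$ with norm up to $x$, where $\log x\ge(\log X)^{1/2}$. Up to $O(2^m\sqrt x)$, such a sum is the difference between the prime counting functions of a quadratic extension $K_1/K_0$ and of $K_0$.

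Both fields have degree $d\ll(\log X)^\epsilon$ and discriminant $D$ with $\log|D|\ll(\log X)^{1/10+2\epsilon}$. So $\log x\ge10d\log^2|D|$. The effective prime ideal theorem [12] then gives each counting function as $\operatorname{Li}(x)$ with error
$$O\Big(x^{\beta}+x\exp\big(-c_2\sqrt{\log x/d}\big)\Big),$$
where $\beta$ is a possible exceptional zero.

Our fields are towers of quadratic extensions. By Stark [22, Lemma 8], a zero above $1-1/(16\log|D|)$ belongs to a quadratic subfield. We have excluded the exceptional one, so $1-\beta\gg(\log X)^{-1/5}$. The error is thus $O(x\exp(-(\log X)^{1/5}))$. A cell near $x$ has $\gg x/\log^2X$ elements, and the lemma follows. ∎

**Definition 9.4.** For $j\geq1$, $\mathcal K_j$ is the reduction mod $\varpi$ of $\{w:\Phi w\equiv0\bmod 2^j\}$, and $\mathcal K_j^*$ is the reduction of $\{\ell:\ell\Phi\equiv0\bmod2^j\}$. The event $\mathcal E_j$ is that some pair in $\mathcal K_j\times\mathcal K_j^*$ gives a solution that is skew and spread.

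The $\mathcal K_j$ form a decreasing sequence of subspaces of $\ker\bar\Phi$. The event $\mathcal E_j$ is determined by $\Phi$ mod $2^j$.

**Lemma 9.5.** *Let $1\le j\le J$, and let $\mathcal E\subset\mathcal E_j$ be an event determined by $\Phi$ mod $2^j$. Then*
$$\Pr(\mathcal E\text{ and }\mathcal K_{j+1}=\mathcal K_j)\le\tfrac12\Pr(\mathcal E)+O\big(\exp(-(\log X)^{\eta/2})\big).$$

*Proof.* Put $m=j+2$. For each value of $\Phi$ mod $2^j$ occurring in $\mathcal E$, choose integral $w$ and $\ell$, killed by $\Phi$ mod $2^j$, that give a skew spread solution. Choose also a high cell at which this solution is $(w^1,\ell^1)$, a low cell at which it is $(w^2,\ell^2)$, and $m-2$ further low cells at which it is 0.

Suppose $\mathcal K_{j+1}=\mathcal K_j$. Then $w=w'+\varpi w''$ with $\Phi w'\equiv0\pmod{2^{j+1}}$. Hence
$$\ell\Phi w\equiv0\pmod{2^j\varpi}.\tag{9.2}$$

Now fix a list of $m$ cells, the presentation, and the primes in the other cells. On each set $C$ of Lemma 9.2, $\Phi$ mod $2^j$ is constant. Consider those $C$ that lie in $\mathcal E$ and for which this list was the one chosen. On such a $C$, $w$ and $\ell$ are constant, and (9.2) prescribes the value in $\mathbf F$ of
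$$\mu_{12}\,\ell^1(w^2)+\mu_{21}\,\ell^2(w^1).$$
Since $\ell^1(w^2)\notin\{0,\ell^2(w^1)\}$, this determines $\mu_{12}$. By (9.1), the part of $C$ where (9.2) holds has measure at most $\frac12\Pr(C)+\mathcal N^{1/2^{m-1}}$.

Sum over the sets $C$ and the at most $r^m$ lists, and average over what was fixed. By Lemma 9.3 and Jensen's inequality, the total error is
$$\exp(O(R^4))\,y^{-1/2^{m+1}}.$$
Since $2^m\ll(\log X)^{\epsilon}$ and $\epsilon<\eta/4$, this is as small as claimed. ∎

**Theorem 9.6.** *Suppose $f$ has full 2-torsion. Then $h(V\otimes\chi_n)=1$ for all but $O(X/(\log X)^\delta)$ positive squarefree $n\le X$ prime to $2N$.*

*Proof.* We always have $h\ge1$, because the kernel of the matrix $\Theta(0)$ of section 3 has rank at least 2. By Lemma 8.1 it is enough to bound the probability that $h\ge2$ in one box.

By Lemma 8.2 we may assume that, for every even lattice, all solutions are spread and $\dim\ker\bar\Phi\le J/10$. If $h\ge2$, Theorem 7.3 gives a lattice for which every $\mathcal E_j$ holds. For this lattice $\mathcal K_{j+1}=\mathcal K_j$ for all but at most $\lfloor J/10\rfloor$ of the $j\le J$.

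Fix a set of $J-\lfloor J/10\rfloor$ levels, and apply Lemma 9.5 to them in increasing order. The probability that $\mathcal E_j$ holds and $\mathcal K_{j+1}=\mathcal K_j$ at all of them is at most
$$2^{-9J/10}+O\big(\exp(-(\log X)^{\eta/2})\big).$$
There are at most $2^{J/2}$ such sets of levels, and boundedly many lattices. So the total probability is $O(2^{-2J/5})$, which is $O((\log X)^{-\delta})$. ∎

*Proof of Theorem 1.2.* Each $f\otimes\chi_D$ is $f'\otimes\chi_n$, where $f'$ is the twist of $f$ by a positive or negative squarefree divisor of $2N$, and $n\le|D|$ is positive, squarefree and prime to $2N$. Apply Theorem 9.6 to these finitely many $f'$, and then apply Theorem 6.5 to each twist of root number $+1$. ∎
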